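\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\En}{\mathcal E}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\title[Foliations by curves of numerical dimension one]
{Abundance and parabolic leaves for foliations by curves of numerical dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

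\begin{document}

\begin{abstract}
We classify, in every dimension, the foliations by curves on projective varieties which have a hyperbolic leaf and whose canonical divisor is nef of numerical dimension one: they are lifted from a hyperbolic orbicurve or from an irreducible quotient of a polydisc. This extends a theorem of Brunella and McQuillan on surfaces. We deduce that abundance fails exactly in the second case, and that the parabolic leaves are not Zariski dense. On varieties of general type no assumption on the leaves is needed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The birational classification of foliations by curves is modelled on that of varieties, with the canonical divisor $K_\F$ of the foliation in place of $K_X$. Foliations for which $K_\F$ is not pseudoeffective have rational leaves~\cite{BM}, and a Minimal Model Program has been developed for the others, see~\cite{McQ08,CaSp}. One is then left with the study of foliations whose canonical divisor is nef.

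Here the two theories part ways. While a proof of abundance for varieties has recently been announced~\cite{OAI}, abundance for foliations is false already on surfaces. The exceptions there are known, and their description is the deepest step in the classification of foliated surfaces.

\begin{thm}[\cite{Bru03,McQ08}]\label{surface.thm}
Let $\F$ be a foliation with reduced singularities on a smooth projective surface, with $\nu(K_\F)=1$. Then either $\kappa(K_\F)=1$, or $\kappa(K_\F)=-\infty$ and $\F$ is a Hilbert modular foliation.
\end{thm}

This raises the following problem.

\begin{prob}\label{main.prob}
In dimension $n\geq 3$, classify the foliations by curves with $K_\F$ nef and $\nu(K_\F)=1$. Do quotients of polydiscs account for every failure of abundance among them?
\end{prob}

The closest results that we know in higher dimension start from a holomorphic distribution of codimension one. Touzet~\cite{Tou} proved an analogue of Theorem~\ref{surface.thm} for the conormal bundle of a codimension one foliation, and Brunella--Pereira--Touzet~\cite{BPT} studied foliations by curves which are direct summands of the tangent bundle. In Problem~\ref{main.prob} no such distribution is given, and to our knowledge the problem was open already for threefolds.

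In this paper we solve it for all foliations with at least one hyperbolic leaf. We call a foliation by curves $\F_0$ on a normal projective variety $X_0$ \emph{nef} if $K_{\F_0}$ is $\mathbb Q$-Cartier and nef, and there is a projective resolution $\mu\colon X\to X_0$ on which the induced foliation $\F$ satisfies
\[
K_\F=\mu^*K_{\F_0}+E,\qquad E\geq 0 \text{ exceptional}.
\]
The last condition holds if $\F_0$ has canonical singularities, and also if $X_0$ is smooth and the singularities of $\F_0$ are arbitrary. We call $\F_0$ \emph{hyperbolic} if some leaf of $\F$ is uniformized by the upper half-plane $\HH$, see \S\ref{poincare.sect}. For this it is enough that one regular point of $\F$ lies on no entire curve tangent to $\F$.

\begin{thm}\label{main.thm}
Let $\F_0$ be a nef hyperbolic foliation by curves on a normal projective variety $X_0$ of dimension $n\geq2$, with $\nu(K_{\F_0})=1$. Then there are an integer $1\leq m\leq n$, an irreducible lattice $\Gamma\subset\PSL_2(\RR)^m$, a dominant rational map
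\[
f\colon X_0\dashrightarrow \HH^m/\Gamma
\]
and a dense Zariski open set $U\subset X$ with the following property. For every leaf meeting $U$, the map $f$ lifts to an isomorphism from the universal cover of the leaf onto a slice $\HH\times\{\mathrm{pt}\}\subset\HH^m$.
\end{thm}

When $m=1$, the group $\Gamma$ is any Fuchsian lattice and the general leaf covers the orbicurve $\HH/\Gamma$. The integer $m$ determines the Kodaira dimension.

\begin{thm}[Theorem~\ref{ab.thm}]\label{ab.intro}
In Theorem~\ref{main.thm}, $\kappa(K_{\F_0})=1$ if $m=1$, and $\kappa(K_{\F_0})=-\infty$ if $m\geq2$.
\end{thm}

Problem~\ref{main.prob} is also related to the Green--Griffiths conjecture. McQuillan~\cite{McQ98} proved that a parabolic leaf on a surface of general type is not Zariski dense. In numerical dimension one we obtain a statement of this kind in every dimension.

\begin{thm}[Theorem~\ref{gt.thm}]\label{gt.intro}
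Let $\F_0$ be a nef foliation by curves with $\nu(K_{\F_0})=1$ on a variety of general type of dimension $n\geq 2$. Then Theorems~\ref{main.thm} and~\ref{ab.intro} apply to $\F_0$, and the union of its parabolic leaves is not Zariski dense.
\end{thm}

These results rest on the construction of the missing transverse foliation.

\begin{thm}\label{trans.thm}
Under the hypotheses of Theorem~\ref{main.thm}, there are a dense Zariski open set $U\subset X$, a representation $\rho\colon\pi_1(U)\to\PSL_2(\RR)$ and a $\rho$-equivariant holomorphic map $\zeta\colon\widetilde U\to\HH$ such that every leaf meeting $U$ is hyperbolic and $\zeta$ is a local isometry for its Poincar\'e metric.
\end{thm}

As in Brunella's proof of Theorem~\ref{surface.thm}, the level sets of $\zeta$ are found as the kernel of the curvature of the leafwise Poincar\'e metric. The difficulty is that this metric degenerates along the parabolic leaves, which might a priori be dense. On surfaces they are controlled by McQuillan's work on entire curves, which is not available to us. Our main idea is to replace that control by a weighted estimate for the curvature. If the estimate holds, the kernel is holomorphic off a divisor. If it fails, the Hodge index theorem shows that $\mu^*K_{\F_0}$ is represented by a current which vanishes along the leaves. Such a current gives an affine structure on the leaves, and comparing it with the hyperbolic structure produces a rational first integral of the kernel.

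Finally, we do not classify the foliations all of whose leaves are parabolic. For those, the question in Problem~\ref{main.prob} has a negative answer: Example~\ref{par.ex} is a foliation on a smooth threefold with $\nu=1$ and $\kappa=0$. So the hyperbolicity assumption cannot be removed.

\section{Preliminaries}

We work over $\CC$. We fix $\mu\colon X\to X_0$ and $E$ as above, put $L=\mu^*K_{\F_0}$, and let $X^\circ$ be the regular locus of $\F$; its complement has codimension at least two. Until the end of Section~\ref{ab.sect}, the hypotheses of Theorem~\ref{main.thm} are in force.

\subsection{Currents}
We write $dd^c=i\partial\db$ and absorb the factor $2\pi$ into Chern classes and currents of integration. A \emph{psh weight} on a line bundle is a singular metric $e^{-\psi}$ whose local weights $\psi\not\equiv-\infty$ are plurisubharmonic. A psh weight $\psi$ on $K_\F$ descends to $K_{\F_0}$ because $X_0$ is normal. Hence $dd^c\psi-[E]$ is a positive current in the class $L$.

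Fix a K\"ahler form $\omega$ in a very ample class and put $\alpha\cdot\beta=\int_X\alpha\wedge\beta\wedge\omega^{n-2}$ for $(1,1)$-classes. Then $L\cdot L=0$. By the Hodge index theorem this form is negative semidefinite on $L^\perp$, and its isotropic vectors there are the multiples of $L$. A closed positive current $R$ with no divisorial part has $R\cdot R\geq0$, since its class is modified nef, cf.~\cite{Bou}. Thus:

\begin{lem}\label{hodge.lemma}
If $R$ is a closed positive $(1,1)$-current with no divisorial part and $R\cdot L=0$, then the class of $R$ is a multiple of $L$.
\end{lem}

We will use the following standard facts, see~\cite{BT,Dem} and~\cite[\S1]{BEGZ}.
\begin{itemize}
\item[(P1)] If psh functions $u_k$ decrease to a locally bounded function $u$, then $u_k\to u$ in $W^{1,2}_{\rm loc}$ and $u_k(dd^cu_k)^p\to u(dd^cu)^p$ weakly.
\item[(P2)] For $R=dd^c\psi\geq0$, the non-pluripolar power $\langle R^p\rangle$ equals $(dd^c\max(\psi,-j))^p$ on $\{\psi>-j\}$ and charges no pluripolar set. It is closed. If the class $\alpha$ of $R$ is nef, then $\int\langle R^p\rangle\wedge\omega^{n-p}\leq\int\alpha^p\wedge\omega^{n-p}$.
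\item[(P3)] If $\psi\leq-1$ is psh, then $\log(-\psi)\in W^{1,2}_{\rm loc}$. Hence there are smooth functions $\beta_j\colon\RR\to[0,1]$, vanishing near $-\infty$, with $\beta_j\to1$ and $d(\beta_j(\psi))\to0$ in $L^2_{\rm loc}$.
\end{itemize}

\subsection{The leafwise Poincar\'e metric}\label{poincare.sect}
Leaves are understood in the sense of~\cite{Bru10}: a leaf of $\F|_{X^\circ}$ is completed to an orbifold by adding its vanishing ends. We only need to know that the added points form a discrete set and that the universal cover maps holomorphically to $X$. We normalize the Poincar\'e form as $\omega_\HH=i\,d\zeta\wedge d\bar\zeta/2(\im\zeta)^2$, and give non-hyperbolic leaves the zero metric.

\begin{thm}[Brunella~\cite{Bru10}]\label{bru.thm}
Let $\F$ be a foliation by curves on a compact connected K\"ahler manifold, with at least one hyperbolic leaf. Then the functions $\varphi=\log\|\xi\|^2_{\rm Poin}$, where $\xi$ is a local generator of $T_\F$, define a psh weight on $K_\F$.
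\end{thm}

We put $T=dd^c\varphi$ and $S=\langle T\rangle\leq T-[E]$. Since $L$ is nef and $L\cdot L=0$, (P2) gives
\begin{equation}\label{MA.eq}
\langle T^2\rangle=0,\qquad S\cdot L=0.
\end{equation}

A \emph{flow box} is a chart $W\times\Delta\subset X^\circ$ with coordinates $(w_1,\dots,w_{n-1},z)$ in which $\F$ is generated by $\xi=\partial_z$. We shrink flow boxes without comment, and subscripts denote derivatives. A plaque lifts injectively to the universal cover of its leaf. So on a hyperbolic plaque $e^\varphi=2|g'|^2/(1-|g|^2)^2$, with $g$ an injective map to the unit disc. In particular
\begin{equation}\label{liouville.eq}
\varphi_{z\bar z}=e^\varphi .
\end{equation}
By the Schwarz lemma and Koebe's distortion theorem, $e^\varphi$ and $\varphi_z$ are bounded independently of the plaque. By~\eqref{liouville.eq}, so are all higher derivatives of $\varphi$ in $z,\bar z$. The psh function $r(w)=\varphi(w,0)$ therefore satisfies $|\varphi-r|\leq C$.

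\subsection{Representations of rank two}

\begin{thm}[\cite{CS,LPT}]\label{cs.thm}
Let $U$ be a smooth quasi-projective variety and $\rho\colon\pi_1(U)\to\PSL_2(\RR)$ a Zariski dense representation which lifts to $\SL_2(\RR)$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $\rho$ is pulled back by a morphism from $U$ to an orbicurve.
\item[(b)] There are an irreducible arithmetic lattice $\Gamma\subset\PSL_2(\RR)^m$, a homomorphism $(\rho_1,\dots,\rho_m)\colon\pi_1(U)\to\Gamma$ and an equivariant holomorphic map $(\zeta_1,\dots,\zeta_m)\colon\widetilde U\to\HH^m$ inducing a morphism $U\to\HH^m/\Gamma$, such that $\rho_1$ is conjugate to $\rho$ in $\PGL_2(\RR)$.
\end{enumerate}
\end{thm}

This is the theorem of Corlette--Simpson; their assumption of quasi-unipotence at infinity was removed by Loray--Pereira--Touzet. They state it for Zariski dense representations in $\SL_2(\CC)$, and in (b) obtain that $\rho$ is the pull-back of a tautological representation of $\Gamma$. Our $\rho$ is unbounded, so this representation is not unitary and is one of the $m$ projections. The conjugating element is real by Zariski density.

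\begin{rem}\label{trace.rem}
In (b), $\Gamma$ is an arithmetic subgroup of a form $G$ of $\PGL_2$ over a totally real field $k$. In particular it injects into each factor. We may assume that the $\rho_j$ are pairwise non-conjugate. Indeed, let $k_0\subset k$ be generated by the traces of $\mathrm{Ad}\,\rho$. By~\cite{Vin}, the image of $\pi_1(U)$ lies in $G_0(k_0)$ for a $k_0$-form $G_0$ of $G$. We replace $\Gamma$ by the arithmetic group $\Gamma\cap G_0(k_0)$ and keep one index $j$ for each non-compact place of $k_0$, including $j=1$. The new map is algebraic by~\cite{Bor}.
\end{rem}

\section{Proof of Theorem~\ref{trans.thm}}

We first explain how to differentiate in a flow box. Let $\partial_w$ be any constant linear combination of the $\partial_{w_k}$, and let $L^p_*$ be the space of functions that are $L^p$ on every set $\{r>-j\}$. We have $\varphi_w\in L^1\cap L^2_*$, and~\eqref{liouville.eq} gives
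\begin{equation}\label{lin.eq}
(\varphi_w)_{z\bar z}=e^\varphi\varphi_w.
\end{equation}
By interior elliptic estimates on the plaques, $\varphi_w$ is smooth on almost every plaque, and each of its derivatives in $z,\bar z$ is bounded by a constant times its $L^1$ norm on a larger plaque. So all these derivatives lie in $L^1\cap L^2_*$.

A \emph{cutoff} is a function $\beta=\beta(r)$, with $\beta$ smooth and vanishing near $-\infty$. For $b\in L^2_*$ and $c\in L^1_*$, we say that $b_{\bar w}=c$ \emph{off the polar set} if $(\beta b)_{\bar w}=\beta c+b\beta_{\bar w}$ as distributions, for every cutoff $\beta$. Such an identity can be differentiated in $z$ and $\bar z$, since cutoffs do not depend on $z$. We will use two further rules.
\begin{itemize}
\item[(R1)] If $g$ is a smooth function of $\varphi$ and $\varphi_z$, then $(gb)_{\bar w}=gc+g_{\bar w}b$ off the polar set. Indeed, the product of $g$ with any cutoff lies in $L^\infty\cap W^{1,2}$ and can be mollified.
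\item[(R2)] If $b\in L^2$ and $c\in L^1$, then $b_{\bar w}=c$ as distributions. This follows from (P3).
\end{itemize}

The next lemma is a weak form of the local computation in~\cite{Bru03}. The identity~\eqref{schum.eq} in its proof is a special case of Schumacher's equation~\cite{Sch}.

\begin{lem}\label{local.lemma}
In a flow box, put
\[
a_k=e^{-\varphi}\varphi_{w_k\bar z},\qquad \eta=dz+\sum_k a_k\,dw_k,\qquad P=\varphi_{zz}-\tfrac12\varphi_z^2 .
\]
Then the following hold, where $(w,a)$ stands for any $(w_k,a_k)$.
\begin{enumerate}
\item $S=ie^\varphi\eta\wedge\bar\eta$. In particular $S$ is non-zero and has $L^1$ coefficients.
\item $a_{\bar z}=0$, and $\db\eta=0$ off the polar set.
\item $\varphi_w=a_z+a\varphi_z$.
\item $P$ is holomorphic, and $P_w=aP_z+2a_zP+a_{zzz}$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a direction $\partial_w$ and put $a=e^{-\varphi}\varphi_{w\bar z}$. Let a superscript $\epsilon$ denote convolution with a radial kernel in the variables $w_1,\dots,w_{n-1}$. The functions $\varphi^\epsilon$ are smooth and psh, they decrease to $\varphi$, and $|\varphi^\epsilon-r^\epsilon|\leq C$. Applying (P1) to $\max(\varphi^\epsilon,-j)+j$ and using~\eqref{MA.eq}, we find that $(\varphi^\epsilon+j)_+(dd^c\varphi^\epsilon)^2\to0$ for every $j$. Hence, if $\beta$ vanishes near $-\infty$,
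\[
\beta(r^\epsilon)\big(\varphi^\epsilon_{w\bar w}\varphi^\epsilon_{z\bar z}-|\varphi^\epsilon_{w\bar z}|^2\big)\to0\quad\text{in }L^1.
\]
By (P1), $\beta(r^\epsilon)\varphi^\epsilon_w\to\beta(r)\varphi_w$ in $L^2$. The derivatives $\partial_z\partial_{\bar z}$ of these functions are $\beta(r^\epsilon)((e^\varphi)_w)^\epsilon$, which also converge in $L^2$. Elliptic estimates on the plaques give $\beta(r^\epsilon)\varphi^\epsilon_{w\bar z}\to\beta(r)ae^\varphi$ in $L^2$. Moreover $\varphi^\epsilon_{z\bar z}=(e^\varphi)^\epsilon\geq e^{\varphi^\epsilon}$ tends boundedly to $e^\varphi$. It follows that
\[
\beta(r^\epsilon)\varphi^\epsilon_{w\bar w}\to\beta(r)|a|^2e^\varphi\quad\text{in }L^1 .
\]
As the direction is arbitrary, $(\varphi^\epsilon+j)_+dd^c\varphi^\epsilon$ tends to $(\varphi+j)_+\,ie^\varphi\eta\wedge\bar\eta$. By (P1) it also tends to $(\varphi+j)_+S$, which proves (1). Passing to the limit in $(\beta(r^\epsilon)\varphi_w^\epsilon)_{\bar w}$, we also obtain
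\begin{equation}\label{ww.eq}
(\varphi_w)_{\bar w}=|a|^2e^\varphi\quad\text{off the polar set.}
\end{equation}

Equation~\eqref{lin.eq} reads $(ae^\varphi)_z=e^\varphi\varphi_w$, which is (3). Differentiating (3) in $\bar z$ gives $(a_{\bar z}e^\varphi)_z=0$. These two identities and their conjugates yield
\begin{equation}\label{schum.eq}
(|a|^2e^\varphi)_{z\bar z}
=\big(a\,\overline{a_{\bar z}}\,e^\varphi+\bar ae^\varphi\varphi_w\big)_{\bar z}
=e^\varphi|a_{\bar z}|^2+e^\varphi|\varphi_w|^2+|a|^2e^{2\varphi}.
\end{equation}
On the other hand, apply $\partial_z\partial_{\bar z}$ to~\eqref{ww.eq}. By~\eqref{lin.eq} and (R1),
\[
(|a|^2e^\varphi)_{z\bar z}=(e^\varphi\varphi_w)_{\bar w}=e^\varphi|\varphi_w|^2+|a|^2e^{2\varphi}.
\]
Hence $a_{\bar z}=0$. Applying $\partial_{\bar z}$ to~\eqref{ww.eq} now gives $(ae^\varphi)_{\bar w}=a(\bar ae^\varphi)_{\bar z}=ae^\varphi\varphi_{\bar w}$. By (R1), $a_{\bar w}=0$ off the polar set. This expression is sesquilinear in the direction $\partial_w$, so (2) follows by polarization.

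Finally, $P$ is bounded and lies in $W^{1,1}$. We have $P_{\bar z}=0$ by~\eqref{liouville.eq}, and
\[
P_{\bar w}=(\bar ae^\varphi)_z-\varphi_z\bar ae^\varphi=e^\varphi\,\overline{a_{\bar z}}=0 .
\]
So $P$ is holomorphic. Substituting (3) in $P_w=\varphi_{wzz}-\varphi_z\varphi_{wz}$ gives the formula in (4).
\end{proof}

Under a change of leaf coordinate $x=x(w,z)$, the new data are given by
\begin{equation}\label{change.eq}
\varphi'=\varphi-\log|x_z|^2,\quad \eta'=x_z\eta,\quad a'=x_za-x_w,\quad P=P'x_z^2+\{x,z\},
\end{equation}
where $\{x,z\}$ is the Schwarzian derivative. Our goal is to prove that $\eta$ is holomorphic on a Zariski open set. Rule (R2) does not apply yet: we only know that $e^{\varphi/2}\eta$ is square integrable.

We turn to global arguments. Put $\Sigma=S\wedge\omega^{n-2}$ and
\[
\En(f,g)=\int_X i\partial f\wedge\db g\wedge\Sigma,\qquad |\partial f|^2_S=i\partial f\wedge\db f\wedge\Sigma ,
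\]
where derivatives are taken almost everywhere. We call a real function \emph{admissible} if it is a smooth function of finitely many bounded quasi-psh functions. Fix a smooth form $\theta$ in the class $L$.

\begin{lem}\label{harm.lemma}
\begin{enumerate}
\item An admissible function $f$ is the limit of uniformly bounded smooth functions, both almost everywhere and for the seminorm defined by $\En$. In particular $d(fS)=df\wedge S$, and $\En(f,g)=-\int f\,dd^cg\wedge\Sigma$ for smooth $g$.
\item Let $v$ be $\theta$-psh, and let $f$ be admissible and zero on $\{v\leq-j\}$ for some $j$. Then $\En(f,v)=\int f\,\theta\wedge\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By the chain rule it suffices to treat a bounded $\omega'$-psh function $f$, with $\omega'$ K\"ahler. Take smooth $\omega'$-psh functions $f_k$ decreasing to $f$, see~\cite{BK}. The numbers $e_k=\int f_k(2\omega'+dd^cf_k)\wedge\Sigma$ are bounded, and for $k<l$
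\[
e_k-e_l=\int(f_k-f_l)(2\omega'+dd^cf_k+dd^cf_l)\wedge\Sigma\geq\En(f_k-f_l,f_k-f_l).
\]
So $(f_k)$ is a Cauchy sequence for $\En$. Its limit is $f$, because $S$ has $L^1$ coefficients and a subsequence of $df_k$ tends to $df$ almost everywhere, by (P1).

(2) Given $\delta>0$, choose a smooth $h$ such that $\omega'=\theta+\delta\omega+dd^ch$ is K\"ahler. Choose $k$ so large that $g=\max(v-h,-k)$ equals $v-h$ on $\{v>-j\}$, and let $g_l$ be smooth $\omega'$-psh functions decreasing to $g$. Since $L\cdot S=0$, the positive measure $(\omega'+dd^cg_l)\wedge\Sigma$ has mass $\delta\int\omega\wedge\Sigma$. Integrating $f$ against it gives
\[
\Big|\int f(\theta+\delta\omega)\wedge\Sigma-\En(f,g_l+h)\Big|\leq\delta\sup|f|\int\omega\wedge\Sigma .
\]
As $l\to\infty$, the term $\En(f,g_l+h)$ tends to $\En(f,g+h)=\En(f,v)$. Now let $\delta\to0$.
\end{proof}

\begin{cor}\label{const.cor}
For every psh weight $\psi$ on $K_\F$ we have $\partial(\varphi-\psi)\wedge\eta=0$ almost everywhere.
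\end{cor}

\begin{proof}
Write $u=\varphi-\psi=v-v'$ with $v,v'$ both $\theta$-psh. Then $v''=\log(e^v+e^{v'})$ is $\theta$-psh as well, and $\db v''=p\,\db v+(1-p)\db v'$ with $p=e^u/(1+e^u)$. Let $f\geq0$ be admissible and zero where $\min(v,v')\leq-j$. By Lemma~\ref{harm.lemma},
\[
0=\En(fp,v)+\En(f(1-p),v')-\En(f,v'')=\int fp(1-p)\,|\partial u|_S^2 .
\]
Hence $|\partial u|_S^2=0$, and we conclude by Lemma~\ref{local.lemma}(1).
\end{proof}

We say that a closed positive $(1,1)$-current $R$ is \emph{basic} if $R(\xi,\bar\xi)=0$ for the local generators $\xi$ of $T_\F$. The proof now splits into two cases, according to whether the class $L$ contains a basic current. The way in which a closed current is extracted in the first case is in the tradition of Ahlfors, cf.~\cite{Sul,McQ98}.

\begin{prop}\label{case1.prop}
If the class $L$ contains no basic current, then $\eta$ is holomorphic on a dense Zariski open set.
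\end{prop}

\begin{proof}
We begin with a consequence of the Hodge index theorem.

\begin{claim}
There are an effective $\mathbb Q$-divisor $D$ with $D\cdot L=0$ and a number $M>0$ such that $(ML-D)\cdot R>0$ for every basic current $R\neq0$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\{D_i\}$ be the set of prime divisors such that $[D_i]$ is basic and $D_i\cdot L=0$. Suppose that a non-trivial combination $D^+-D^-$ of them has square zero, where $D^\pm$ are effective without common components. As $D^+\cdot D^-\geq0$, both $D^\pm$ have square zero. One of them is then numerically a positive multiple of $L$, against our assumption. So the $D_i$ are finite in number, with negative definite intersection matrix. Define $D=\sum d_iD_i$ by $D\cdot D_i=-1$ for all $i$. Intersecting $D$ with its negative part shows that it is effective.

Let $R\neq0$ be basic with $R\cdot L=0$. Every term of its Siu decomposition is basic and orthogonal to $L$. The residual term vanishes, by Lemma~\ref{hodge.lemma} and our assumption. So $R$ is a combination of the $[D_i]$, and $-D\cdot R>0$. Since $L\cdot R\geq0$ on the compact set of basic currents of mass one, any sufficiently large $M$ works.
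\end{proof}

Write $T-[E]=\theta+dd^cv$ and $[D]=\theta_D+dd^c\sigma$, with $\theta_D$ smooth and $v,\sigma\leq0$. Fix a smooth non-decreasing $\beta$ with $\beta=0$ on $(-\infty,-2]$, $\beta(0)=1$ and $\beta'>0$ on $[-1,0]$. By Lemma~\ref{harm.lemma}, as $k\to\infty$,
\begin{align*}
\En(\beta(v/k),v)&=\int\beta(v/k)\,\theta\wedge\Sigma\longrightarrow L\cdot S=0,\\
\En(\beta(\sigma/k),\sigma)&=\int\beta(\sigma/k)\,\theta_D\wedge\Sigma\longrightarrow D\cdot S=0 .
\end{align*}
The last equality holds because the class of $S$ is a multiple of $L$, by Lemma~\ref{hodge.lemma}. Therefore
\begin{equation}\label{flux.eq}
\int_{\{v>-k\}}|\partial v|^2_S+\int_{\{\sigma>-k\}}|\partial\sigma|^2_S=o(k).
\end{equation}

Given $0<\epsilon<1/M$, use the nefness of $L$ to choose a smooth $h$ with $\theta+dd^ch\geq-\epsilon^2\omega$. Put
\[
\Psi=-v+(1-M\epsilon)h+\epsilon\sigma,\qquad
\gamma=(1-M\epsilon)(\theta+dd^ch)+\epsilon(M\theta-\theta_D).
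\]
Let $\chi(t)=e^t/(1+e^{t-j})$. This function is bounded, satisfies $0\leq\chi'\leq\chi$, and increases to $e^t$ as $j\to\infty$. With $f_k=\beta(v/k)\beta(\sigma/k)$, the function $f_k\chi(\Psi)$ is admissible, and Lemma~\ref{harm.lemma} gives
\[
\int f_k\chi'(\Psi)|\partial\Psi|_S^2+\int\chi(\Psi)\,i\partial f_k\wedge\db\Psi\wedge\Sigma=-\int f_k\chi(\Psi)\,\gamma\wedge\Sigma .
\]
By~\eqref{flux.eq} and the Cauchy--Schwarz inequality, the second integral tends to zero as $k\to\infty$, and so does the mass of $df_k\wedge S$. Put
\[
m_j=\int\chi(\Psi)\,\omega\wedge\Sigma,\qquad\Theta=\chi(\Psi)S/m_j .
\]
In the limit we obtain $d\Theta=\chi'(\Psi)\,d\Psi\wedge S/m_j$ and
\[
0\leq\frac1{m_j}\int\chi'(\Psi)|\partial\Psi|^2_S\leq\epsilon^2-\epsilon\int\Theta\wedge(M\theta-\theta_D)\wedge\omega^{n-2}.
\]
The current $\Theta$ is positive of mass one. Using Cauchy--Schwarz and $\chi'\leq\chi$, we deduce
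\begin{equation}\label{theta.eq}
\int\Theta\wedge(M\theta-\theta_D)\wedge\omega^{n-2}\leq\epsilon,\qquad \|d\Theta\|\leq C\sqrt\epsilon,
\end{equation}
where $\|\cdot\|$ is the mass and $C$ depends neither on $\epsilon$ nor on $j$. Since $E$ is effective, $\varphi-v$ is locally bounded above on $X$, so that locally
\[
\Theta(\xi,\bar\xi)\leq e^{\Psi+\varphi}/m_j\leq C_\epsilon/m_j .
\]

Suppose that $m_j\to\infty$ for every $\epsilon$. Choose $j=j(\epsilon)$ with $C_\epsilon/m_j\leq\epsilon$, and let $R$ be a weak limit of the corresponding currents $\Theta$ as $\epsilon\to0$. Then $R$ is closed, positive, basic and of mass one, and $(ML-D)\cdot R\leq0$ by~\eqref{theta.eq}. This contradicts the claim.

Hence $\int e^\Psi\omega\wedge\Sigma<\infty$ for some $\epsilon$. On $X^\circ\setminus(D\cup E)$ the function $\Psi+\varphi$ is locally bounded, so $\eta$ is locally square integrable there. It is holomorphic by Lemma~\ref{local.lemma}(2) and (R2).
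\end{proof}

The second case needs one more lemma. By an \emph{affine structure} on a flow box we mean a leaf coordinate $z$, given up to the holomorphic changes $z\mapsto A(w)z+B(w)$.

\begin{lem}\label{affine.lemma}
Let $U\subset X^\circ$ be a dense Zariski open set. It is impossible to assign to the small flow boxes in $U$, compatibly with restriction, unordered pairs of affine structures, possibly equal, in whose coordinates $P=0$ and $(a_k)_{zz}=0$ for all $k$.
\end{lem}

\begin{proof}
Suppose otherwise. In such a coordinate put
\[
\tau=\tfrac12|\varphi_z|^2e^{-\varphi},\qquad b=\frac{\varphi_z}{1+\tau},\qquad\alpha=b\,\eta .
\]
By~\eqref{change.eq}, $\tau$ and $\alpha$ depend only on the affine structure. Also $|b|^2\leq e^\varphi$, so $i\alpha\wedge\bar\alpha\leq S$.

Let $V=\partial_w-a\partial_z$. By Lemma~\ref{local.lemma}(3) and $a_{zz}=0$, we have
\[
V\varphi=a_z,\qquad V\varphi_z=a_z\varphi_z,\qquad V\varphi_{\bar z}=0 .
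\]
Hence $V\tau=0$. Conjugating gives $\bar V\tau=\bar V\varphi_z=0$, so $\db b=b_{\bar z}\,\bar\eta$. From $P=0$ and~\eqref{liouville.eq} we get $\tau_{\bar z}=\frac12\varphi_{\bar z}(1-\tau)$, and then $b_{\bar z}=e^\varphi(1+\tau^2)/(1+\tau)^2$. By Lemma~\ref{local.lemma}(2) and (R1),
\[
-i\,\db\alpha=\frac{1+\tau^2}{(1+\tau)^2}\,S
\]
off the polar set. As $\alpha\in L^2$, this holds as distributions by (R2).

The sum $\alpha'$ of the two forms $\alpha$ is defined on all of $U$ and lies in $L^2(X)$. It satisfies $-i\db\alpha'=cS$ on $U$, for a function $1\leq c\leq2$. This equation extends to $X$ by (P3), applied to the logarithm of a local equation of a divisor containing $X\setminus U$. Stokes' theorem gives $\int cS\wedge\omega^{n-1}=0$, which is absurd.
\end{proof}

\begin{prop}\label{case2.prop}
If the class $L$ contains a basic current $R$, then $\eta$ is proportional to $dJ$ for a non-constant rational function $J$. In particular, $\eta$ is holomorphic on a dense Zariski open set.
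\end{prop}

\begin{proof}
Let $\psi$ be a weight on $K_\F$ with $dd^c\psi=R+[E]$. In a flow box, positivity forces all coefficients of $R$ involving $dz$ to vanish. Hence $\psi_z$ is meromorphic, and holomorphic off $E$. On $X^\circ\setminus E$ the leaf coordinates in which $\psi_z=0$ form an affine structure. In such a coordinate, Corollary~\ref{const.cor} reads $\varphi_w-\psi_w=a\varphi_z$. By Lemma~\ref{local.lemma}(3) this says $a_z=\psi_w$, and so $a_{zz}=0$.

By~\eqref{change.eq} and Lemma~\ref{local.lemma}(4), the expression
\[
q=\big(P-\psi_{zz}+\tfrac12\psi_z^2\big)dz^2
\]
is independent of the leaf coordinate and defines a meromorphic section of $2K_\F$ on $X^\circ$. It extends to a rational section on $X$. In the affine coordinates $q=P\,dz^2$, so $q\neq0$ by Lemma~\ref{affine.lemma}.

Away from $E$ and the divisor of $q$, choose leaf coordinates $x$ with $q=dx^2$. They are unique up to $x\mapsto\pm x+B(w)$. Let $a'$ and $J$ denote the functions $a$ and $P$ computed in the coordinate $x$. By~\eqref{change.eq}, $J$ is a well-defined meromorphic function on $X^\circ$, hence a rational function. Since $x_z=\sqrt P$ and $a_{zz}=0$, Lemma~\ref{local.lemma}(4) gives
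\[
a'_z=(x_za-x_w)_z=\frac{2a_zP+aP_z-P_w}{2\sqrt P}=0 .
\]
The same lemma, in the coordinate $x$, now reads $J_w=a'J_x$, that is, $dJ=J_x\,\eta'$.

It remains to show that $J$ is not constant. Suppose that $J=-\lambda^2/2$ with $\lambda\in\CC$. Consider the leaf coordinates $e^{\pm\lambda x}$ if $\lambda\neq0$, and $\pm x$ if $\lambda=0$. They define an unordered pair of affine structures that does not depend on the choice of $x$. By~\eqref{change.eq} and $a'_x=0$, we have $P=0$ and $a_{zz}=0$ in these coordinates. This contradicts Lemma~\ref{affine.lemma}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{trans.thm}]
By Propositions~\ref{case1.prop} and~\ref{case2.prop}, $\eta$ is holomorphic on a dense Zariski open set $U\subset X^\circ$. By Lemma~\ref{local.lemma}(3), $\varphi$ is locally Lipschitz on $U$. In particular it is finite, so every leaf meeting $U$ is hyperbolic.

The equation $\partial S=0$ gives $d\eta=-\partial\varphi\wedge\eta$. Thus $\ker\eta$ is a holomorphic foliation on $U$, transverse to $\F$. Take a local submersive first integral of it as the leaf coordinate $z$. Then $a_k=0$, so $\varphi$ depends only on $z$ by Lemma~\ref{local.lemma}(3). Hence $T=\zeta^*\omega_\HH$ for a local biholomorphism $\zeta(z)$ with values in $\HH$, unique up to $\PSL_2(\RR)$. Analytic continuation of $\zeta$ gives the required map and its monodromy $\rho$.
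\end{proof}

\section{Proof of Theorem~\ref{main.thm}}

Let $U$, $\zeta$ and $\rho$ be as in Theorem~\ref{trans.thm}, and let $\Lambda$ be the image of $\rho$. The passage from a transverse hyperbolic structure to a quotient of a polydisc by means of Theorem~\ref{cs.thm} follows Touzet~\cite{Tou}.

After shrinking $U$, we may assume that $T_\F|_U$ is generated by a vector field $\xi$. The functions $(\xi\zeta)^{-1/2}$ and $\zeta(\xi\zeta)^{-1/2}$ on $\widetilde U$ then span a representation of $\pi_1(U)$ that lifts $\rho$ to $\SL_2(\RR)$.

\begin{rem}\label{leaf.rem}
Let $\iota\colon\HH\to X$ be the universal cover of a leaf meeting $U$. The set $Z=\iota^{-1}(X\setminus U)$ is closed and discrete. A germ of $\zeta\circ\iota$ is a local isometry of $\HH$, so we may normalize $\iota$ to make it the identity. Suppose that $g$ is meromorphic on $\widetilde U$ with $dg\wedge d\zeta=0$, and that the germ $g\circ\iota$ extends to a meromorphic function $h$ on $\HH$. Then $g=h(\zeta)$ near one point, and hence on all of $\widetilde U$.
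\end{rem}

\begin{lem}\label{dense.lemma}
The group $\Lambda$ is Zariski dense. In particular, it is discrete or dense in $\PSL_2(\RR)$.
\end{lem}

\begin{proof}
Otherwise $\Lambda$ preserves a set of one or two points of $\mathbb P^1(\CC)$. Replacing the points in $\HH$ by their conjugates, we may assume that this set is disjoint from $\HH$. Composing $\zeta$ with a M\"obius transformation that sends one of these points to infinity gives a leaf coordinate in which $P=0$ and $a_k=0$. This contradicts Lemma~\ref{affine.lemma}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.thm}]
{\bf Case $\Lambda$ discrete.} The map $\zeta$ induces a holomorphic map $f\colon U\to\HH/\Lambda$. By Remark~\ref{leaf.rem}, its image has countable complement. We have
\[
\int_{\HH/\Lambda}\Big(\int_{f^{-1}(y)}\omega^{n-1}\Big)\,\omega_\HH(y)=\int_US\wedge\omega^{n-1}<\infty .
\]
So almost every fibre has finite volume, and its closure is a hypersurface of $X$ by Bishop's theorem~\cite{Bis}. Volumes of hypersurfaces are bounded below by a positive constant. Hence $\HH/\Lambda$ has finite area, and $\Gamma=\Lambda$ is a lattice. After passing to a torsion-free subgroup of finite index, the big Picard theorem~\cite{Kob} shows that $f$ is algebraic. By Remark~\ref{leaf.rem}, the theorem holds with $m=1$.

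{\bf Case $\Lambda$ dense.} We apply Theorem~\ref{cs.thm}. Suppose that (a) holds. On each component of a general fibre of the map to the orbicurve, $\zeta$ is single-valued with values in $\HH$, hence constant. So there is a non-constant rational function $g$ on $X$ with $dg\wedge d\zeta=0$. By Remark~\ref{leaf.rem}, $g=h(\zeta)$ with $h$ meromorphic on $\HH$. Then $h$ is $\Lambda$-invariant and non-constant, which is impossible.

Thus (b) holds, and we normalize it as in Remark~\ref{trace.rem}. As $\Lambda$ is dense, $m\geq2$. Let $f\colon U\to\HH^m/\Gamma$ be the induced morphism.

We first show that we may take $\zeta_1=\zeta$. Composing $\zeta_1$ with an isometry of $\HH$, we get a $\rho$-equivariant map $\zeta'$ that is holomorphic or antiholomorphic. Let $B\subset U$ be a smooth algebraic curve on which $\zeta$ is not constant. The hyperbolic distance $d(\zeta,\zeta')$ is a subharmonic function on $B$, because both maps are harmonic. By the Schwarz lemma it is $O(\log\log|t|^{-1})$ at a puncture $t=0$, so it is constant. If the constant were positive, the second variation formula for the distance would force $d\zeta$ to have real rank at most one on $B$, cf.~\cite{SY}. Hence $\zeta'=\zeta$ on every such $B$, and so everywhere. In particular the isometry preserves the orientation, and we may assume that $\zeta_1=\zeta$ and $\rho_1=\rho$.

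Let $\iota$ and $Z$ be as in Remark~\ref{leaf.rem}. The image of $\pi_1(\HH\setminus Z)$ in $\Gamma$ has trivial first component, so it is trivial. Therefore each $\zeta_j\circ\iota$ is single-valued, and it extends to a holomorphic map $h_j\colon\HH\to\HH$.

\begin{claim}
For $j\geq2$, the function $\zeta_j$ is constant along the leaves.
\end{claim}

\begin{proof}[Proof of the claim]
Otherwise $\psi=\log\big(|\xi\zeta_j|^2/2(\im\zeta_j)^2\big)$ is a psh weight on $K_\F|_U$. The Schwarz lemma for the maps $h_j$ gives $\psi\leq\varphi$, so $\psi$ extends to a psh weight on $K_\F$. By Corollary~\ref{const.cor}, $\varphi-\psi$ is locally a function of $\zeta$. Where $\xi\zeta_j\neq0$, the form $\zeta_j^*\omega_\HH=dd^c\psi$ is therefore a multiple of $d\zeta\wedge d\bar\zeta$. So $d\zeta_j\wedge d\zeta=0$, and $\zeta_j=h_j(\zeta)$ by Remark~\ref{leaf.rem}.

Now $h_j$ is non-constant and intertwines $\rho_1$ with $\rho_j$. The function $h_j^*\omega_\HH/\omega_\HH$ is $\Lambda$-invariant, hence a positive constant, and comparing curvatures shows that the constant is $1$. Thus $h_j\in\PSL_2(\RR)$ conjugates $\rho_1$ to $\rho_j$, contrary to Remark~\ref{trace.rem}.
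\end{proof}

By the claim, $f\circ\iota$ lifts to an isomorphism onto a slice $\HH\times\{\mathrm{pt}\}$. Since $\Gamma$ is irreducible, its projection to the last $m-1$ factors is dense. So the image of the slice is dense in $\HH^m/\Gamma$. Hence $f$ is dominant and $m\leq n$.
\end{proof}

\section{Failure of abundance}\label{ab.sect}

Since $E$ is effective and exceptional, $\kappa(K_{\F_0})=\kappa(K_\F)$, and this number is at most $\nu(K_{\F_0})=1$. We compute it by comparing pluricanonical sections of $\F$ with automorphic forms for $\Lambda$.

\begin{thm}\label{ab.thm}
In Theorem~\ref{main.thm}, $\kappa(K_{\F_0})=1$ if $m=1$, and $\kappa(K_{\F_0})=-\infty$ if $m\geq2$.
\end{thm}

\begin{proof}
{\bf Case $m=1$.} Let $h$ be a cusp form of weight $2k$ for $\Gamma$. Then $h(\zeta)\,d\zeta^k$ restricts to a section $s$ of $kK_\F$ on $U$, and $|s|^2e^{-k\varphi}$ is bounded. As $\varphi$ is locally bounded above, $s$ extends to $X$. The dimension of the space of cusp forms grows linearly in $k$, so $\kappa(K_\F)=1$.

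{\bf Case $m\geq2$.} Here $\Lambda$ is dense. Suppose that $s\neq0$ is a section of $kK_\F$ with $k>0$, and write $s=g\,(d\zeta|_\F)^k$ on $\widetilde U$. Corollary~\ref{const.cor}, applied to $\psi=\frac1k\log|s|^2$, shows that $dg\wedge d\zeta=0$. The pull-back $\iota^*s$ is a meromorphic $k$-differential on $\HH$, so $g=h(\zeta)$ with $h$ meromorphic on $\HH$, by Remark~\ref{leaf.rem}. The function $|h|(\im\zeta)^k$ is $\Lambda$-invariant, hence a non-zero constant. This is impossible, because $\log\im\zeta$ is not harmonic.
\end{proof}

\section{Parabolic leaves}

Theorem~\ref{bru.thm} shows that the parabolic leaves of a hyperbolic foliation form a pluripolar set. In numerical dimension one, Theorem~\ref{trans.thm} improves this: they lie in a proper algebraic subset. On varieties of general type this holds unconditionally.

\begin{thm}\label{gt.thm}
Let $\F_0$ be a nef foliation by curves with $\nu(K_{\F_0})=1$, and suppose that $X$ is of general type and of dimension $n\geq2$. Then $\F_0$ is hyperbolic, and the union of its parabolic leaves is not Zariski dense.
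\end{thm}

\begin{proof}
Suppose that no leaf is hyperbolic. By~\cite{Bru10}, either all leaves are rational, so that $X$ is uniruled, or all are uniformized by $\CC$. In the second case Brunella's theorem on parabolic foliations~\cite{Bru10} states that the universal covers of the leaves through a small transversal $W$ form a trivial family. This gives a meromorphic map $W\times\CC\dashrightarrow X$ of maximal rank. As $X$ is of general type, the map extends meromorphically to $W\times\mathbb P^1$ by~\cite{KO}, and $X$ is again uniruled. Both cases are absurd. So $\F_0$ is hyperbolic, and by Theorem~\ref{trans.thm} its parabolic leaves lie in $X\setminus U$.
\end{proof}

We end with an example showing that, when all leaves are parabolic, abundance can fail in a way that does not occur on surfaces.

\begin{ex}\label{par.ex}
Fix $\tau\in\HH$. Let $X$ be the quotient of $\CC\times\mathbb P^1\times\mathbb P^1$ by the commuting transformations
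\[
(t,x,y)\mapsto(t+1,x,y),\qquad(t,x,y)\mapsto(t+\tau,\,x-2\pi i,\,e^{-2\pi it}y).
\]
It is the fibre product of two ruled surfaces over an elliptic curve, hence a smooth projective threefold. The vector field $\partial_t+xy\,\partial_y$ is invariant. It has no zeros and has a simple pole along $D=\{x=\infty\}$, so it defines a foliation with $K_\F\sim D$.

The divisor $D$ is pulled back from the ruled surface with coordinates $(t,x)$. That surface is the projectivization of the non-split extension of $\mathcal O$ by $\mathcal O$. Its section at infinity is nef of square zero, and no multiple of it moves; this is Serre's example, see~\cite[Chapter VI]{Har}. Thus $K_\F$ is nef, with $\nu(K_\F)=1$ and $\kappa(K_\F)=0$. The leaves outside $D$ are parametrized by $t\in\CC$.
\end{ex}

\end{document}
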